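# Algebraic relations between Painlevé transcendents, for all parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the algebraic relations among non-classical solutions of the six Painlevé equations, for arbitrary parameters and arbitrary independent variables. Outside Picard's case of $P_{VI}$, every relation comes from the classical Bäcklund and folding transformations. In the same generality we prove that all higher variational equations have maximal Galois group, and we prove an Ax–Schanuel theorem.

## 1. Introduction

### Previous results

Nishioka [Ni] proved that distinct solutions of $P_I$, together with their derivatives, are algebraically independent. Nagloo and Pillay [NP1] showed that, for generic parameters, every dependence among solutions of a Painlevé equation comes from a pair of solutions. Independence for generic parameters followed in [NP2, N3], and pairs of generic equations were treated in [N2, FN].

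Freitag and Nagloo [FN, §1] asked whether Bäcklund transformations account for all relations, for all parameters, outside Picard's case. Eagles and Nagloo [EN], building on [N1], recently proved this for the family $P_{II}$ with one common independent variable. To my knowledge, no such classification was known for $P_{III}$–$P_{VI}$, between different families at arbitrary parameters, or for different independent variables.

The Galois groupoid was known to be maximal for $P_I$ [Ca], for $P_{VI}$ outside Picard's case [CL], for special cases such as $P_{II}(0)$ [CW], and for very general parameters [CD]. Ax–Schanuel theorems such as [Ax, PT, BCFN] concern equations governed by a finite-dimensional group.

### New results

Fix an algebraically closed differential field $(\mathcal U,\partial)$ with constants $\mathbb C$. For a nonconstant $t\in\mathcal U$, write $y'=\partial y/\partial t$.

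A *Painlevé transcendent* is a pair $(t,y)$ solving one of $P_I$–$P_{VI}$, with $t,y,y'$ algebraically independent over $\mathbb C$. This excludes only the algebraic and Riccati solutions. As usual we omit the equations solvable by quadratures: $P_{III}$ with $\alpha=\gamma=0$ or $\beta=\delta=0$, and $P_V$ with $\gamma=\delta=0$.

We use three further terms.

- A transcendent is *generic* over a differential field $K\supseteq\mathbb C(t)$ if $y,y'$ are algebraically independent over $K$.
- Two transcendents are *related* if they are joined by a chain of Bäcklund transformations, foldings and inverse foldings. These are listed in §2. Related transcendents have algebraically dependent variables $t$, and their fields $\mathbb C(t,y,y')$ have the same algebraic closure.
- An equation is *Picard* if it is Bäcklund equivalent to $P_{VI}$ with $(\alpha,\beta,\gamma,\delta)=(0,0,0,\frac12)$.

**Theorem A.** *Let $(t_i,y_i)$, $1\le i\le n$, be non-Picard Painlevé transcendents, each generic over a differential field $K$ with $\mathbb C(t_1,\dots,t_n)\subseteq K\subseteq\mathcal U$. Then*
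$$\operatorname{trdeg}_K K(y_1,y_1',\dots,y_n,y_n')=2n$$
*if and only if no two of them are related. Moreover, each remains generic after adjoining to $K$ any solutions of Picard equations whose independent variables lie in $K$.*

Thus the question of Freitag and Nagloo has a positive answer once foldings are included. Picard equations must be excluded, because the group law of the Legendre curve gives relations among triples of their solutions.

For one equation with parameters $a$, §2 defines an explicit group $\Pi_a$ of order at most $4$.

**Corollary B.** *Consider solutions of one non-Picard equation, with the same variable $t$, each generic over $K$. They are algebraically independent over $K$, together with their derivatives, if and only if they lie in distinct $\Pi_a$-orbits.*

Let $G_r$ be the group of $r$-jets of area-preserving automorphisms of $(\mathbb C^2,0)$.

**Theorem C.** *For every non-Picard Painlevé equation and every $r\ge1$, the $r$-th variational equation along a transcendent has Picard–Vessiot group $G_r$ over $\overline{\mathbb C(t)}(y,y')$.*

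In Malgrange's language, the Galois groupoid is transversally the full area-preserving pseudogroup.

**Theorem D (Ax–Schanuel).** *Let $t_1,\dots,t_n$ be nonconstant holomorphic functions on a connected complex manifold $U$. Put $y_i=f_i(t_i)$ and $y_i'=f_i'(t_i)$, where the $f_i$ are holomorphic branches of non-Picard Painlevé transcendents. If no two pairs $(t_i,y_i)$ are related, then*
$$\operatorname{trdeg}_{\mathbb C}\mathbb C(t_i,y_i,y_i':1\le i\le n)\ \ge\ 2n+\operatorname{rank}(dt_1,\dots,dt_n).$$

The main idea is that a Painlevé transcendent which is algebraic over another cannot ramify along a curve transverse to the flow, since that would create a movable branch point. Algebraic relations therefore give unramified covers of Okamoto's space with its Riccati curves removed. After undoing at most two foldings, this surface is simply connected. Earlier arguments of the form "algebraic implies rational" are due to Nishioka [Ni] for $P_I$ and Nagloo [N1] for $P_{II}$. The folding of $P_{II}$ is also used in [EN].

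## 2. Equations, surfaces and foldings

This section collects the classical facts that we use.

Put $\vartheta=t\,d/dt$. Classical substitutions [GLS, OKSO] reduce every equation under consideration to one of eight normal forms. One is
$$\mathrm{III}_8:\qquad \vartheta^2\log y=\tfrac12(y-t/y).$$
The others are the systems $q'=H_p$, $p'=-H_q$ below. Here $y=q$, except that $y=1-1/q$ in type V.

| Type | Hamiltonian | Diagram |
|---|---|---|
| I | $H=\frac12p^2-2q^3-tq$ | $\tilde E_8$ |
| II | $H=\frac12p^2-(q^2+\frac t2)p-a_1q$ | $\tilde E_7$ |
| IV | $H=qp(p-q-t)-a_1p-a_2q$ | $\tilde E_6$ |
| $\mathrm{III}_7$ | $tH=q^2p^2+a_1qp+tp+q$ | $\tilde D_7$ |
| $\mathrm{III}_6$ | $tH=q^2p(p-1)+(a_1+b_1)qp+tp-a_1q$ | $\tilde D_6$ |
| V | $tH=q(q-1)p(p+t)-(a_1+a_3)qp+a_1p+a_2tq$ | $\tilde D_5$ |
| VI | $t(t-1)H=q(q-1)(q-t)\,p\big(p-\frac{\theta_0}{q}-\frac{\theta_1}{q-1}-\frac{\theta_t-1}{q-t}\big)+\rho(\rho+\theta_\infty)q$ | $\tilde D_4$ |

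Define $a_0$ and $b_0$ by $\sum a_j=b_0+b_1=1$. In type VI, $\theta_0+\theta_1+\theta_t+\theta_\infty+2\rho=1$. In general statements, $a=(a_j)$ denotes the list of all these parameters.

### The Okamoto–Sakai surface

Let $K\supseteq\mathbb C(t)$ be an algebraically closed differential field with $\partial\mathbb C=0$ and $\partial t\neq0$. The system extends $\partial$ to $F=K(q,p)$. The Lie derivative $L$ on forms over $K$, given by $L(f\,dg)=\partial f\,dg+f\,d(\partial g)$, kills $\omega=dq\wedge dp$. Topological statements are understood after embedding a countable field of definition in $\mathbb C$, fixing the parameters.

The following facts are due to Okamoto [Ok] and Sakai [Sa]; see also [STT, ST, OKSO, KNY].

**(S1)** The $(q,p)$-plane lies in a smooth projective rational surface $S$ of Picard rank $10$. The divisor of $\omega$ is $-D$, where $D=\sum m_iD_i$ is a normal crossing configuration of $(-2)$-curves. Its dual graph is the affine Dynkin diagram in the table, with marks $m_i$. In particular $D\cdot D_i=0$. The derivation $\partial$ is regular on $M=S\setminus D$.

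The function $q$ is a morphism $S\to\mathbb P^1$. The fibres containing components of $D$ lie over $\{\infty\}$ in types I and II, $\{0,\infty\}$ in types III and IV, $\{0,1,\infty\}$ in type V, and $\{0,1,t,\infty\}$ in type VI.

**(S2)** The construction marks $\operatorname{Pic}S$ by a fixed lattice, in which the classes of the $D_i$ and of the fibres of $q$ do not depend on $a$ or $t$. The group $H_2(M,\mathbb Z)$ is the orthogonal complement $D^\perp$ of the $D_i$. The period of $\omega$ on the class $[D]\in D^\perp$ is nonzero. Let $\chi:D^\perp\to\mathbb C$ be the period map, scaled so that $\chi([D])=1$.

The *roots* are the classes of square $-2$ in $D^\perp$. There are none in types I and $\mathrm{III}_7$. Otherwise they form an affine root system (two copies of $\tilde A_1$ for $\mathrm{III}_6$), with simple roots $\alpha_j$ satisfying $\chi(\alpha_j)=a_j$. If $a_j=0$, then $\alpha_j$ is effective.

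**(S3)** The lattice isometries permuting the $D_i$ form the extended affine Weyl group $\widetilde W$. It acts on the family of equations by the classical Bäcklund transformations. Its *diagram automorphisms* are the elements permuting the simple roots, so all elements qualify if there are no roots. Each diagram automorphism is realized by isomorphisms of surfaces inducing that isometry.

By a *Bäcklund transformation* we mean a composite of elements of $\widetilde W$, constant scalings of $t$ and $y$ between Painlevé equations, and the reductions to normal form and their inverses.

Order $\mathbb C$ lexicographically by real and imaginary parts. When there are roots, the Weyl group moves any parameter into the alcove where all $a_j\ge0$. **We always normalize the parameters in this way.**

The diagram automorphisms and the scalings preserving a normal form generate a group. Let $\Pi$ be its subgroup fixing $t$, and let $\Pi_a$ be the stabilizer of $a$ in $\Pi$. The standard formulas give:

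- I: $\Pi$ is trivial.
- II: $y\mapsto\pm y$.
- IV and V: the cyclic rotations of the $a_j$.
- VI: the Klein four-group permuting the $\theta$'s.
- $\mathrm{III}_6$: $y\mapsto\pm y,\ \pm t/y$, which swap $a_0,a_1$ and $b_0,b_1$ independently.
- $\mathrm{III}_7$: integer translations of $a_1$, so $\Pi_a$ is trivial.

For $\mathrm{III}_8$, let $\Pi_a$ be generated by $y\mapsto t/y$.

### Foldings

The *foldings* are the following known maps $(t,y)\mapsto(T,Y)$; see [TOS, GLS]. They can be checked by substitution. The last column is the degree $[K(y,y'):K(Y,Y')]$.

| Source → target | Substitution | Degree |
|---|---|---|
| $\mathrm{II}(\frac12,\frac12)\to\mathrm{II}(1,0)$ | $T=ct,\ Y=\frac{y'}{cy},\ c^3=-2$ | 2 |
| $\mathrm{IV}(\frac13,\frac13,\frac13)\to\mathrm{IV}(1,0,0)$ | $T=ct,\ Y=-\frac{c\,u_2^2}{3u_1},\ c^2=\zeta^2-\zeta$ | 3 |
| $\mathrm V(a_0,a_1,a_0,a_1)\to\mathrm{III}_6(2a_0,2a_1;1,0)$ | $T=\frac{t^2}{16},\ Y=\frac{2p+t}{4(2q-1)}$ | 2 |
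| $\mathrm{III}_6(\frac12,\frac12;b_0,b_1)\to\mathrm V(b_0,0,b_1,0)$ | $T=-8\sqrt{-t},\ Y=\big(\frac{y+\sqrt{-t}}{y-\sqrt{-t}}\big)^2$ | 2 |
| $\mathrm{III}_6(\frac12,\frac12;\frac12,\frac12)\to\mathrm{III}_8$ | $T=t^2,\ Y=y^2$ | 2 |
| $\mathrm{VI}(\theta_0,\theta_1,\theta_1,\theta_0)\to\mathrm{VI}(0,0,2\theta_1,2\theta_0)$ | $T=\frac{(1+\sqrt t)^2}{4\sqrt t},\ Y=\frac{(y+\sqrt t)^2}{4y\sqrt t}$ | 2 |

Here $\zeta=e^{2\pi i/3}$ and $u_k=(t+q-p)-\zeta^kq+\zeta^{2k}p$. Type VI parameters are listed as $(\theta_0,\theta_1,\theta_t,\theta_\infty)$, so the Picard equation is $\mathrm{VI}(0,0,0,0)$.

Call an equation *primitive* in the following cases:

- types I and $\mathrm{III}_7$;
- types II and $\mathrm{III}_6$, with no zero parameter;
- type IV, with at most one zero parameter;
- type V, with $(a_0,a_2)\neq(0,0)$ and $(a_1,a_3)\ne(0,0)$;
- type VI, with at most one $\theta$ equal to zero.

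Up to diagram automorphisms, every other equation is a target in the table. Reading the table backwards at most twice reaches a primitive equation, unless we start from the Picard equation, which folds onto itself. Hence **every non-Picard transcendent is related to a primitive one**. We call the latter a *primitive lift*.

## 3. Geometry of the surface

In this section the type is not $\mathrm{III}_8$. Curves are irreducible and closed in $S$.

**Lemma 3.1.** *A root $\alpha$ is positive if and only if either $\chi(\alpha)>0$, or $\chi(\alpha)=0$ and $\alpha$ is effective. Every curve contained in $M$ is a $(-2)$-curve of class $\alpha_j$, for some $j$ with $a_j=0$.*

*Proof.* A positive root has $\chi\ge0$. If $\chi=0$, it is a sum of simple roots with $a_j=0$, so it is effective. A root and its negative cannot both be effective. This proves the first assertion.

A curve $C\subset M$ has $\chi(C)=0$, so its class is not proportional to $[D]$. The Hodge index theorem and adjunction give $C^2=-2$. Its class is therefore a sum of effective simple roots with $a_j=0$. Since $C$ is the only effective divisor in its class, this sum has one term. ∎

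Let $X$ be the complement in $M$ of these finitely many curves. Thus a curve $C$ meets $X$ if and only if $C\cdot D>0$, and all other curves are $(-2)$-curves.

At a point $P\in D_i$, choose local coordinates $x,z$ with $D_i=\{x=0\}$. If $P$ is a *corner* $D_i\cap D_j$, also require $D_j=\{z=0\}$.

**Lemma 3.2.** *There are integers $n_i\ge1$ with the following properties.*

1. *At a non-corner $P$, the derivation $\partial_P=x^{n_i}\partial$ preserves $\mathcal O_P$. We have $\partial_Px=Ax$ and $\partial_Pz=B$, with $A,B\in\mathcal O_P$ and $B(P)\neq0$.*
2. *At a corner $P$, the derivation $\partial_P=x^{n_i}z^{n_j}\partial$ preserves $\mathcal O_P$. We have $\partial_Px=Ax$ and $\partial_Pz=Bz$, where $A,B$ are units and $m_iA(P)+m_jB(P)=0$.*

*Proof.* Let $n_i\ge0$ be least such that $x^{n_i}\partial$ preserves the local ring of $D_i$ and its maximal ideal. Then $\partial_P$ preserves $\mathcal O_P$, and $A,B$ are regular. Put $N=\sum n_iD_i$ and $h_i=n_i+m_i-1$.

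At a corner, write $\omega=u\,x^{-m_i}z^{-m_j}dx\wedge dz$ with $u$ a unit. Let $\partial^0$ be the extension of $\partial|_K$ killing $x$ and $z$. It preserves $\mathcal O_P$. The identity $L\omega=0$ reads
$$(x\partial_x-h_i)(uA)+(z\partial_z-h_j)(uB)+x^{n_i}z^{n_j}\partial^0u=0.\tag{1}$$

Suppose $n_i>0$. If $B$ vanished on $D_i$, then by (1) so would $A$, contradicting the minimality of $n_i$. The restrictions of the $\partial_P$ to $D_i$ are $K$-linear, so they define a nonzero section $\sigma_i$ of $T_{D_i}(-\text{corners})\otimes\mathcal O(N)$. This line bundle has degree
$$e_i:=(N-D_{\rm red})\cdot D_i.$$
Thus $e_i\ge0$ whenever $n_i>0$. Also $\sum_i m_ie_i=0$.

Let $Z=\{i:n_i=0\}$ and $D_Z=\sum_{i\in Z}D_i$. For $i\in Z$ we have $e_i\ge-D_Z\cdot D_i$. Hence
$$0\ge\sum_{i\in Z}m_ie_i\ge-D_Z\cdot\sum_{i\in Z}m_iD_i=D_Z\cdot\sum_{i\notin Z}m_iD_i.$$
Since $D$ is connected, $Z$ is either empty or the whole index set. In the second case $\partial$ is regular on $S$, so $\partial q$ is constant on the general fibre of $q$. This is false, because $H_p$ depends on $p$.

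Therefore all $n_i>0$, all $e_i=0$, and the $\sigma_i$ vanish nowhere. This gives the assertions about units. The divisor $\sum h_iD_i=N-D_{\rm red}+D$ is orthogonal to every $D_i$, so it is a positive multiple of $D$. Evaluating (1) at $P$ gives the last assertion. ∎

The next lemma is a residue argument in the style of Camacho and Sad.

**Lemma 3.3.** *Let $\mathcal L$ be a line bundle on $S$. Let $\nabla$ be an additive operator on its rational sections with $\nabla(f\ell)=(\partial f)\ell+f\nabla\ell$. Suppose that at each $P\in D$ the operator $\nabla_P$, rescaled like $\partial_P$, preserves $\mathcal L_P$. Then $\mathcal L\cdot D=0$.*

*Proof.* Restrict $\nabla_P$ to $D_i$ and divide by $\sigma_i$. This gives a connection on $\mathcal L|_{D_i}$, regular except for logarithmic poles at the corners. The degree of $\mathcal L|_{D_i}$ is minus the sum of its residues.

At a corner, write $\nabla_P\ell=\lambda\ell$ for a local generator $\ell$. The residues on $D_i$ and $D_j$ are $\lambda(P)/B(P)$ and $\lambda(P)/A(P)$. Their contribution to $\sum m_i\deg\mathcal L|_{D_i}$ vanishes, because $m_i/B(P)+m_j/A(P)=0$. ∎

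A curve is *invariant* if $\partial$ preserves its ideal at its generic point. The following is the irreducibility theorem of Nishioka, Umemura, Watanabe and others, in the form we need; compare [ST].

**Proposition 3.4.** *No curve meeting $X$ is invariant. Consequently, a solution generic over $K$ is either generic or algebraic over any larger differential field. In particular, $F$ has no differential subfield of transcendence degree one over $K$, and no new constants.*

*Proof.* If $C\not\subset D$ is invariant, Lemma 3.3 applies to $\mathcal O(-C)$ with $\nabla=\partial$, and gives $C\cdot D=0$.

A solution of transcendence degree one over a larger algebraically closed differential field has an invariant curve as its locus. This must be one of the finitely many curves in $M$. These are defined over $K$, so the solution is not generic over $K$. ∎

**Proposition 3.5.** *For a primitive equation:*

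1. *$X$ is simply connected;*
2. *$\mathcal O(X)=K$;*
3. *$[\omega]\ne0$ in $H^2(X,\mathbb C)$;*
4. *$X$ has no nonzero regular algebraic $1$-form.*

*Proof.* (1) If $X=M$, then $X$ contains $\mathbb C^2$ as a Zariski open set, and we are done.

Otherwise, after a diagram automorphism, the zero parameters are among $a_2$ in type IV, $a_1,a_2$ in type V, or $\theta_0,\rho$ in type VI. The vanishing of $a_2$ or $\rho$ makes $p=0$ invariant. The vanishing of $a_1$ or $\theta_0$ makes $q=0$ invariant. By Lemma 3.1 and Proposition 3.4, the closures of these invariant lines are exactly the curves in $M$. So $X\supset(\mathbb C^*)^2$, and $\pi_1(X)$ is abelian.

The group $H_1(X,\mathbb Z)$ is the cokernel of $H^2(S,\mathbb Z)\to H^2(S\setminus X,\mathbb Z)$. It vanishes if the components of $S\setminus X$ form a basis of a primitive sublattice. These components are linearly independent, and their span contains $[D]$. In the even lattice $[D]^\perp/\mathbb Z[D]$ they span, up to sign,
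$$E_6\oplus A_1\quad\text{or}\quad D_k\oplus A_l\qquad(k=4,5;\ l=1,2).$$
The nonzero discriminant classes have the following norms modulo $2$: $\frac43$ for $E_6$; $1$ for $D_4$; $1$ and $\frac54$ for $D_5$; $\frac12$ for $A_1$; $\frac23$ for $A_2$. No nonzero class in any of the displayed sums has even norm. So these sums have no proper even overlattice, and the span is primitive.

(2) If $f\in\mathcal O(X)$ were nonconstant, some $f-c$ would vanish on a curve meeting $X$. Its poles are orthogonal to $D$, so $\operatorname{div}(f-c)\cdot D>0$. This is impossible.

(3) The kernel of $H^2(M,\mathbb C)\to H^2(X,\mathbb C)$ is spanned by the classes of the removed curves. They pair to zero with $[D]\in H_2(M)$, whereas $\omega$ does not.

(4) For a regular $1$-form $\eta$, (2) gives $d\eta=c\,\omega$ with $c\in K$, and (3) gives $c=0$. By (1) and Grothendieck's comparison theorem, $\eta=df$ with $f\in\mathcal O(X)$. Hence $\eta=0$. ∎

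## 4. Classification of algebraic relations

Let $C$ be a curve meeting $X$, with uniformizer $\pi$. By Proposition 3.4, $\partial\pi$ is a unit in its local ring $\mathcal O_C\subset F$. Put $\partial_1=(\partial\pi)^{-1}\partial$. The Taylor map
$$f\longmapsto\sum_{k\ge0}(\partial_1^kf)|_C\ \pi^k/k!$$
identifies the completion of $\mathcal O_C$ with $K(C)[[\pi]]$, and $\partial_1$ with $d/d\pi$.

Every extension $\nu$ of $\operatorname{ord}_C$ to an algebraic extension of $F$ therefore comes from an embedding into Puiseux series in $\pi$ over $\overline{K(C)}$. There $\partial$ is a unit times $d/d\pi$. It follows that, for $f\ne0$,
$$\nu(\partial f)=\nu(f)-1\ \text{ if }\nu(f)\neq0,\qquad \nu(\partial f)>-1\ \text{ if }\nu(f)=0.\tag{T}$$

**Lemma 4.1.** *Let the equation be primitive and let $E/F$ be finite. Suppose that for every $C$ meeting $X$ and every extension $\nu$ of $\operatorname{ord}_C$, the valuation ring of $\nu$ contains a $\partial$-stable subring with fraction field $E$. Then $E=F$.*

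*Proof.* If an element $f$ of this subring had $\nu(f)\notin\mathbb Z$, then (T) would give $\nu(\partial^kf)=\nu(f)-k<0$ for large $k$. So $\nu(E^\times)=\mathbb Z$.

The normalization of $X$ in $E$ is thus unramified in codimension one. It is étale by purity of the branch locus, and trivial by Proposition 3.5(1). ∎

The next lemma is an algebraic form of the Painlevé property. It does not assume that the equation is primitive.

**Lemma 4.2.** *Let $\nu:F^\times\to\mathbb Q$ be a valuation, trivial on $K$, that satisfies (T) and has residue field of transcendence degree one over $K$. Then its centre on $S$ is a curve meeting $M$.*

*Proof.* We exclude the three other possibilities.

Suppose the centre is $D_i$ or a non-corner point of $D_i$. Use Lemma 3.2 at a non-corner point of the centre. Since $\nu(x)>0$ and $\nu(z)\ge0$, we obtain the contradiction
$$-1=\nu(\partial x/x)\ge-n_i\nu(x)=\nu(\partial z)>-1.$$

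Suppose the centre is a corner. Choose positive integers $r,s$ such that $f=x^r/z^s$ has value zero. Since $A(P)/B(P)$ is a negative rational number, $rA-sB$ is a unit. Thus $\nu(\partial f/f)=\nu(\partial x/x)=-1$, contradicting (T).

Suppose the centre is a point $P\in M$. The ring $\mathcal O_P$ is $\partial$-stable. By (T), the value of a nonzero $f\in\mathcal O_P$ is the least integer $k$ with $(\partial^kf)(P)\ne0$. If $f,g\in\mathcal O_P$ both have value $k$, put $c=(\partial^kf)(P)/(\partial^kg)(P)\in K$. Leibniz's rule gives $\nu(f-cg)>k$. So the residue field is $K$, a contradiction. ∎

Now consider a second system over $K$, with variable $\tilde t\in K$, field $\tilde F$ and surface $\tilde S$.

**Proposition 4.3.** *Suppose the first equation is primitive and $\tilde F$ is a differential subfield of $\overline F$ over $K$. Then $\tilde F\subseteq F$. If both equations are primitive, then $\tilde F=F$, and the birational map $\phi:S\dashrightarrow\tilde S$ is an isomorphism.*

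*Proof.* The field $E=F\tilde F$ is finite over both $F$ and $\tilde F$. Let $C$ meet $X$, and let $\nu$ extend $\operatorname{ord}_C$ to $E$. By Lemma 4.2, $\nu|_{\tilde F}$ is centred on a curve $\tilde C$ meeting $\tilde M$. The ring generated by $\mathcal O_C$ and $\mathcal O_{\tilde C}$ is $\partial$-stable and has fraction field $E$. Lemma 4.1 gives $E=F$. If both equations are primitive, symmetry gives $\tilde F=F$.

The same argument shows that $\phi$ contracts no curve meeting $X$. So it can contract only $(-2)$-curves. Choose a resolution $S\leftarrow W\to\tilde S$ in which no $(-1)$-curve is contracted by both maps.

If $W\to\tilde S$ were not an isomorphism, it would contract a $(-1)$-curve. This curve would be the strict transform of a $(-2)$-curve of $S$, which is impossible because blowing up does not increase self-intersection. Hence $\phi$ is a morphism. The Picard ranks are equal, so it is an isomorphism. ∎

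**Proposition 4.4.** *Suppose $K$ has constants $\mathbb C$. An isomorphism $\phi:S\to\tilde S$ compatible with $\partial$ is a composite of a diagram automorphism and a constant scaling.*

*Proof.* By Lemma 3.2, $D$ is the polar locus of $\partial$. So $\phi(D)=\tilde D$, and the types agree. The forms $\phi^*\tilde\omega$ and $\omega$ have the same divisor, so they are proportional, and $\phi$ preserves $\chi$. By Lemma 3.1 it preserves positive roots, and hence simple roots.

By (S3), after composing with a diagram automorphism we may assume that $\phi$ preserves the marking. It then preserves the fibration $q$ and each special fibre listed in (S1). In type VI this gives $\tilde y=y$ and $\tilde t=t$. In the other types it gives
$$\tilde y=\lambda y+\mu\ \ (\mathrm{I,II}),\qquad \tilde y=\lambda y\ \ (\mathrm{III,IV}),\qquad \tilde y=y\ \ (\mathrm V),$$
with $\lambda\in K^\times$ and $\mu\in K$. We compare the scalar equations, using the independence of $y,y'$ over $K$.

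*Types I, II and IV.* The equations are
$$y''=6y^2+t,\qquad y''=2y^3+ty+a_1-\tfrac12,\qquad y''=\frac{y'^2}{2y}+\tfrac32y^3+2ty^2+\cdots,$$
where the omitted terms are multiples of $y$ and $1/y$. Put $s=d\tilde t/dt$.

The coefficient of $y'$ shows that $\lambda^2/s$ is constant in types I and II, and that $\lambda/s$ is constant in type IV. The top power of $y$ gives $\lambda s^2=1$ in type I and $\lambda^2s^2=1$ in the others. Hence $\lambda$ and $s$ are constant. In types I and II the next power of $y$ gives $\mu=0$. The displayed terms containing $t$ then show that $\tilde t/t$ is constant.

*Types III and V.* Put $c=\vartheta\tilde t/\tilde t$. Written with $\vartheta$, these equations have no term linear in $\vartheta y$. This forces $c$ to be constant. The equations $\mathrm{III}_6$ and $\mathrm{III}_7$ are
$$\vartheta^2\log y=y^2+(a_1-b_1)y+(a_0-b_1)\frac ty-\frac{t^2}{y^2},\qquad \vartheta^2\log y=-2y+a_0\frac ty-\frac{t^2}{y^2}.$$
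Their highest and lowest powers of $y$ show that $\lambda$ and $\tilde t/t$ are constant. In type V, the term $-t^2y(y+1)/(2(y-1))$ in $\vartheta^2y$ gives $c^2\tilde t^2=t^2$. ∎

**Proof of Theorem A.** Related transcendents are dependent. For the converse, replace $K$ by $\overline K$ and each transcendent by a primitive lift. Put
$$K_j=\overline{K(y_1,y_1',\dots,y_j,y_j')}.$$

If the transcendence degree is less than $2n$, some $y_m$ is not generic over $K_{m-1}$. Take the least $j$ such that $y_m$ is not generic over $K_j$. Then $1\le j<m$. By Proposition 3.4, $y_m\in K_j$. Since $y_m$ is generic over $K_{j-1}$, so is $y_j$. Propositions 4.3 and 4.4, applied over $K_{j-1}$, show that $(t_j,y_j)$ and $(t_m,y_m)$ differ by a Bäcklund transformation.

For the last assertion, adjoin the Picard solutions one at a time, taking algebraic closures. Suppose a primitive $y$ is generic over $K$ but not over $K(z,z')$, where $z$ solves a Picard equation. Then $z$ is generic over $K$ and algebraic over $F=K(y,y')$.

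The Picard equation folds onto itself. Successive lifts of $z$ therefore generate extensions of $K(z,z')$ of degree $2^k$, for every $k$. By Proposition 4.3 they all lie in the finite extension $F$. This is a contradiction. ∎

**Proof of Corollary B.** By Theorem A, it suffices to show that the solutions of the given equation which are interalgebraic with a generic solution $y$ form its $\Pi_a$-orbit. For primitive equations this follows from Propositions 4.3 and 4.4.

Consider a non-Picard folding of degree $d$, from parameters $\tilde a$ to parameters $a$. The lists in §2 give $|\Pi_{\tilde a}|=d\,|\Pi_a|$ in each of the six cases. With the source variable fixed, each generic solution of the target has exactly $d$ lifts.

So if the interalgebraicity classes in the source have size $|\Pi_{\tilde a}|$, those in the target have size $|\Pi_a|$. Since $\Pi_a$ acts freely on generic solutions, these classes are its orbits. ∎

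## 5. The Galois groups

Take $K=\overline{\mathbb C(t)}$. Let $\mathcal A\cong F[[\xi,\eta]]$ be the completion of $F\otimes_KF$ along the diagonal. It has maximal ideal $\mathfrak m$ and derivation $\partial\otimes1+1\otimes\partial$. Concretely, $(q+\xi,p+\eta)$ solves the same system as $(q,p)$.

The differential module $\mathcal A/\mathfrak m^{r+1}$ is the linear form of the $r$-th variational equation. Its Picard–Vessiot group $\Gamma_r$ preserves the multiplication and the area form, so $\Gamma_r\subseteq G_r$.

**Proof of Theorem C.** A finite extension of $F$ can only shrink $\Gamma_r$, so we may assume that the equation is primitive. As in [Ca, CL], the task is to exclude invariant webs and invariant affine structures.

*Step 1: $\Gamma_1=SL_2$.* Otherwise the identity component of $\Gamma_1$ is solvable. Then $\Omega^1_{F/K}=\mathfrak m/\mathfrak m^2$ has an $L$-stable line over a finite extension of $F$. Let $E$ be the field of definition of this line.

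Let $C$ meet $X$, and let $\nu$ extend $\operatorname{ord}_C$ to $E$. In a suitably ordered basis of $\Omega^1_{\mathcal O_C/K}$, the line is spanned by $e_1+we_2$ with $\nu(w)\ge0$. The slope $w$ generates $E$ and satisfies a Riccati equation over $\mathcal O_C$. So $\mathcal O_C[w]$ is $\partial$-stable, and Lemma 4.1 gives $E=F$.

The line thus defines a foliation $\mathcal G$ on $S$ and a saturated invertible subsheaf $\mathcal L\subset\Omega^1_S(\log D_{\rm red})$. By Lemma 3.2, the rescaled operator $L_P$ preserves logarithmic forms, and therefore preserves $\mathcal L_P$. Lemma 3.3 gives $\mathcal L\cdot D=0$. The canonical class $K_{\mathcal G}$ differs from $-\mathcal L$ by a divisor supported on $D$. Hence $K_{\mathcal G}\cdot D=0$.

The foliation has no rational first integral $g$. Otherwise $d(\partial g)=L(dg)\in F\,dg$, so $\partial g$ would be algebraic over $K(g)$, contrary to Proposition 3.4.

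By Miyaoka's theorem [Br, Ch. 7], a foliation on a projective surface has pseudoeffective canonical class unless it is birational to a rational fibration. So there is a Zariski decomposition $K_{\mathcal G}=Z_++Z_-$, with $Z_+$ nef and $Z_-$ effective. As $D$ is nef, both parts are orthogonal to $D$. The Hodge index theorem gives $Z_+\in\mathbb Q[D]$, and $Z_-$ is supported off $X$.

It follows that $\mathcal L|_X$ is torsion. It is trivial because $X$ is simply connected. A generator is a nonzero regular $1$-form, contradicting Proposition 3.5(4).

*Step 2: $\Gamma_2=G_2$.* The kernel of $G_2\to SL_2$ is the irreducible module $\operatorname{Sym}^3\mathbb C^2$. So if $\Gamma_2\ne G_2$, then $\Gamma_2\cong SL_2$ is reductive, and the sequence of differential modules
$$0\to\operatorname{Sym}^2\Omega^1_{F/K}\to\mathfrak m/\mathfrak m^3\to\Omega^1_{F/K}\to0$$
splits. A retraction $s$ defines a torsion-free rational connection by $\nabla df=s(1\otimes f-f\otimes1)$. This connection commutes with $L$.

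It has no pole along a curve $C$ meeting $X$. Indeed, the matrix of $s$ satisfies a linear differential system over $\mathcal O_C$, whereas $\partial$ strictly increases the order of a pole. So $\nabla$ is regular on $X$.

Write $\nabla\omega=\theta\otimes\omega$. Then $L\theta=0$, so $\theta=0$ by Step 1. The curvature divided by $\omega$ is then a traceless endomorphism commuting with $L$, so it also vanishes.

On the simply connected complex surface $X$, we can therefore write $\omega=\eta_1\wedge\eta_2$ with parallel holomorphic $1$-forms $\eta_i$. They are closed because $\nabla$ is torsion-free, and so they are exact. This contradicts Proposition 3.5(3).

*Step 3: all $r$.* The Lie algebra of $G_r$ is $\bigoplus_{d=2}^{r+1}\operatorname{Sym}^d\mathbb C^2$, with the truncated Poisson bracket. By Step 2, $\operatorname{Lie}\Gamma_r$ has elements with any prescribed leading term of degree $2$ or $3$. By irreducibility, $\{\operatorname{Sym}^3,\operatorname{Sym}^d\}=\operatorname{Sym}^{d+1}$. Hence all leading terms occur. Since $G_r$ is connected, $\Gamma_r=G_r$. ∎

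**Corollary 5.1.** *Let the equation be non-Picard, and let $E\supseteq F$ be a differential field of finite transcendence degree over $F$. Put $\mathcal A_E=E[[\xi,\eta]]$. Then the formal disc $\operatorname{Spf}\mathcal A_E$ has no invariant smooth formal curve. It also has no $E$-automorphism commuting with $\partial$ whose linear part is $2\cdot\mathrm{id}$.*

*Proof.* We may take $E$ algebraically closed. Picard–Vessiot groups commute with extension of constants. So the group over $E$ has codimension at most $\operatorname{trdeg}(E/F)$ in $G_r$, for every $r$.

This group would preserve the jet of the curve, or commute with the jet of the automorphism. But the stabilizer of the $r$-jet of a smooth curve has codimension $r$. An automorphism with linear part $2\cdot\mathrm{id}$ is formally linearizable, so its centralizer has dimension at most $4$. Both are impossible for large $r$. ∎

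## 6. The Ax–Schanuel theorem

We first show that algebraic correspondences respect the independent variable. We use Puiseux solutions at infinity, which [EN] also uses for $P_{II}$.

**Lemma 6.1.** *Let $q$ be a Puiseux series in $1/t$ over a field of constants $\kappa\supseteq\mathbb C$. If $q$ comes from a solution of one of the seven Hamiltonian systems, its coefficients generate a field of transcendence degree at most one over $\mathbb C$.*

*Proof.* Suppose two coefficients $c_1,c_2$ are algebraically independent. Choose derivations $\varepsilon_1,\varepsilon_2$ of $\kappa/\mathbb C$ with $\varepsilon_ic_j=\delta_{ij}$, and let them act coefficientwise. The series $u_i=\varepsilon_iq$ are linearly independent over $\kappa$. With $g=tH_{pp}$, we have
$$0\neq u_1\vartheta u_2-u_2\vartheta u_1=g\,(\varepsilon_1q\,\varepsilon_2p-\varepsilon_2q\,\varepsilon_1p).$$
The last factor is constant, because the system is Hamiltonian. So the Wronskian has degree $\deg g$, where $\deg$ denotes the leading exponent in $t$.

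We claim that $2\deg u_i\le\deg g$. Note that $\deg u_i\le\deg(q-c)$ for every $c\in\mathbb C(t)$.

- In types III and V, $g=2q^2$ and $g=2q(q-1)$ respectively, so the claim is immediate.
- In type VI, $g=2q(q-1)(q-t)/(t-1)$. If $\deg q<1$, then $\deg g=\deg q+\deg(q-1)$. Otherwise $\deg g\ge\deg q+\deg(q-t)$.
- In types I and II, $g=t$ and $\deg q\le\frac12$. In type IV, $g=2tq$ and $\deg q\le1$. These bounds hold because otherwise the top power of $q$ would dominate every other term of the scalar equation.

The claim forces $\deg u_1=\deg u_2=\frac12\deg g$. But then the terms of degree $\deg g$ in the Wronskian cancel, a contradiction. ∎

**Proposition 6.2.** *Suppose two primitive transcendents in $\mathcal U$ satisfy $\overline{\mathbb C(t,y,y')}=\overline{\mathbb C(\tilde t,\tilde y,\tilde y')}$. Then $\tilde t\in\overline{\mathbb C(t)}$, and they are related.*

*Proof.* Put $K=\overline{\mathbb C(t)}$, and suppose $\tilde t\notin K$. Since $\mathcal O(X)=K$, a coefficient of the minimal polynomial of $\tilde t$ over $F$ has a pole along a curve $C$ meeting $X$. So $\nu(\tilde t)<0$ for some extension $\nu$ of $\operatorname{ord}_C$ to $\overline F$.

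As in §4, embed $\overline F$ in Puiseux series with constant coefficients in $\kappa=\overline{K(C)}$. Because $\tilde t$ has a pole, we can re-expand these series in $1/\tilde t$. By Lemma 6.1, the residue field of $\mathbb C(\tilde t,\tilde y,\tilde y')$ has transcendence degree at most one over $\mathbb C$. But $\kappa$ is algebraic over this residue field and has transcendence degree two. This is a contradiction.

Hence $\tilde t\in K$, and Theorem A applies. ∎

**Proof of Theorem D.** Shrinking $U$, replace the transcendents by primitive lifts. Put $F_i=\mathbb C(t_i,q_i,p_i)$, with its Painlevé derivation $v_i$. Let $E$ be the algebraic closure of the compositum of the $F_i$. Let $V_i\subset\Omega^1_{E/\mathbb C}$ be the plane spanned by
$$dq_i-v_i(q_i)\,dt_i,\qquad dp_i-v_i(p_i)\,dt_i.$$
These forms pull back to zero on $U$. As in [Ax], it therefore suffices to show that the sum $V=\sum V_i$ is direct.

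Suppose it is not. Pass to a minimal dependent subfamily, and redefine $E$ and $V$ accordingly. Then $n\ge2$, any $n-1$ of the planes are independent, and $\dim V$ is $2n-1$ or $2n-2$.

Let $\mathcal F\subset\operatorname{Der}(E/\mathbb C)$ be the annihilator of $V$. It consists of the derivations that restrict to a multiple of $v_i$ on each $F_i$, so it is closed under brackets. Since $dt_1$ does not vanish on $U$, we have $dt_1\notin V$. Choose $\partial\in\mathcal F$ with $\partial t_1=1$.

*The formal leaf space.* Complete $E\otimes_{\mathbb C}E$ along the diagonal, and let $\mathcal B$ be the subring killed by $1\otimes\mathcal F$. By the formal Frobenius theorem, $\mathcal B$ is a power series ring over the left factor $E$, with cotangent space $V$. The same construction with $E\otimes F_i$ and $1\otimes v_i$ gives a subring $\mathcal B_i\subset\mathcal B$ with cotangent space $V_i$.

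The derivation $\partial\otimes1$ preserves $\mathcal B$ and each $\mathcal B_i$. On $\mathcal B$ it equals $\partial\otimes1+1\otimes\partial$, so it preserves the maximal ideals. Setting $1\otimes t_1=t_1\otimes1$ identifies $\mathcal B_1$ with the differential algebra $\mathcal A_E$ of Corollary 5.1.

We thus have $\partial$-equivariant submersions
$$\pi_i:W=\operatorname{Spf}\mathcal B\longrightarrow W_i=\operatorname{Spf}\mathcal B_i,$$
which together embed $W$ in $\prod W_i$. There are three cases.

*Case 1: $\dim V=2n-1$.* The fibre $\pi_2=\dots=\pi_n=0$ is an invariant smooth formal curve, and $\pi_1$ embeds it in $W_1$. This contradicts Corollary 5.1.

*Case 2: $\dim V=2n-2$ and $n\ge3$.* The fibre $\pi_4=\dots=\pi_n=0$ is smooth of dimension four. Any two of $\pi_1,\pi_2,\pi_3$ identify it with the corresponding product. It is therefore the graph of an equivariant map $\mu:W_2\times W_3\to W_1$, and both $\mu_2=\mu(\cdot,0)$ and $\mu_3=\mu(0,\cdot)$ are isomorphisms. The map
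$$w\longmapsto\mu(\mu_2^{-1}w,\mu_3^{-1}w)$$
is an equivariant automorphism of $W_1$ with linear part $2\cdot\mathrm{id}$. This also contradicts Corollary 5.1.

*Case 3: $n=2$ and $V_1=V_2$.* Now $\Omega^1_{E/\mathbb C}$ is spanned by $V$, $dt_1$ and $dt_2$. So $E$ has transcendence degree $3$ or $4$.

If it is $4$, we can choose $\partial$ with $\partial t_2=0$. Then $F_2$ consists of constants, so $E$ has transcendence degree one over its constants. But $F_1$ has constant field $\mathbb C$ by Proposition 3.4. It is therefore linearly disjoint over $\mathbb C$ from the constants of $E$. Since $F_1$ has transcendence degree three, this is impossible.

So $E=\overline{F_1}=\overline{F_2}$. Its constant field is $\mathbb C$, and Proposition 6.2 applies with $\mathcal U=E$. The two transcendents are related, contrary to the hypothesis. ∎

## References

- [Ax] J. Ax, *On Schanuel's conjectures*, Ann. of Math. 93 (1971).
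- [BCFN] D. Blázquez-Sanz, G. Casale, J. Freitag, J. Nagloo, *A differential approach to Ax–Schanuel, I*, arXiv:2102.03384.
- [Br] M. Brunella, *Birational Geometry of Foliations*, Springer, 2015.
- [Ca] G. Casale, *Le groupoïde de Galois de $P_1$ et son irréductibilité*, arXiv:math/0510657.
- [CD] G. Casale, D. Davy, *Spécialisation du groupoïde de Galois d'un champ de vecteurs*, arXiv:2004.09122.
- [CL] S. Cantat, F. Loray, *Holomorphic dynamics, Painlevé VI equation and character varieties*, arXiv:0711.1579.
- [CW] G. Casale, J.-A. Weil, *Galoisian methods for testing irreducibility of order two nonlinear differential equations*, arXiv:1504.08134.
- [EN] C. Eagles, J. Nagloo, *On transformations in the second Painlevé family*, arXiv:2611.17179.
- [FN] J. Freitag, J. Nagloo, *Algebraic relations between solutions of Painlevé equations*, arXiv:1710.03304.
- [GLS] V. Gromak, I. Laine, S. Shimomura, *Painlevé Differential Equations in the Complex Plane*, de Gruyter, 2002.
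- [KNY] K. Kajiwara, M. Noumi, Y. Yamada, *Geometric aspects of Painlevé equations*, J. Phys. A 50 (2017).
- [N1] J. Nagloo, *Geometric triviality of the strongly minimal second Painlevé equations*, Ann. Pure Appl. Logic 166 (2015).
- [N2] J. Nagloo, *On transformations in the Painlevé family*, J. Math. Pures Appl. 107 (2017).
- [N3] J. Nagloo, *Algebraic independence of generic Painlevé transcendents: $P_{III}$ and $P_{VI}$*, Bull. London Math. Soc. 52 (2020).
- [Ni] K. Nishioka, *Algebraic independence of Painlevé first transcendents*, Funkcial. Ekvac. 47 (2004).
- [NP1] J. Nagloo, A. Pillay, *On algebraic relations between solutions of a generic Painlevé equation*, arXiv:1112.2916.
- [NP2] J. Nagloo, A. Pillay, *On the algebraic independence of generic Painlevé transcendents*, Compos. Math. 150 (2014).
- [Ok] K. Okamoto, *Sur les feuilletages associés aux équations du second ordre à points critiques fixes de P. Painlevé*, Japan. J. Math. 5 (1979).
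- [OKSO] Y. Ohyama, H. Kawamuko, H. Sakai, K. Okamoto, *Studies on the Painlevé equations V*, J. Math. Sci. Univ. Tokyo 13 (2006).
- [PT] J. Pila, J. Tsimerman, *Ax–Schanuel for the $j$-function*, Duke Math. J. 165 (2016).
- [Sa] H. Sakai, *Rational surfaces associated with affine root systems and geometry of the Painlevé equations*, Comm. Math. Phys. 220 (2001).
- [ST] M.-H. Saito, H. Terajima, *Nodal curves and Riccati solutions of Painlevé equations*, arXiv:math/0201225.
- [STT] M.-H. Saito, T. Takebe, H. Terajima, *Deformation of Okamoto–Painlevé pairs and Painlevé equations*, arXiv:math/0006026.
- [TOS] T. Tsuda, K. Okamoto, H. Sakai, *Folding transformations of the Painlevé equations*, Math. Ann. 331 (2005).
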